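# Tate's conjecture implies the Beilinson, Parshin and generalized Bloch conjectures in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard conjecture "homological equivalence equals numerical equivalence" implies that all motives are Schur-finite, and that all Chow motives over finite fields are Kimura-finite. Consequently Tate's conjecture over finite fields implies the conjectures of Beilinson and Parshin. It also implies the generalized Bloch conjecture for every smooth projective variety in characteristic $p$. The main tool is the geometric Langlands correspondence for $GL_r$.

## 1. Introduction

The Hodge, Tate and standard conjectures concern cohomology classes of cycles. The conjectures of Bloch, Beilinson and Kimura concern rational equivalence. Voisin [V1, V2] showed that, for general complete intersections, conjectures of the first kind imply one of the second kind. We prove such implications for arbitrary smooth projective varieties.

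Chow groups have rational coefficients. Fix a characteristic $p\ge 0$ and a prime $\ell\neq p$. The two hypotheses we consider are:

* **$D_p$.** On every smooth projective variety over $\overline{\mathbb F}_p$ (over $\overline{\mathbb Q}$ if $p=0$), $\ell$-adic homological equivalence equals numerical equivalence.
* **$T_p$** (Tate, $p>0$). For every smooth projective $X$ over a finite field $\mathbb F_q$ of characteristic $p$, the order of the pole of $Z(X,t)$ at $q^{-j}$ is the rank of $CH^j(X)$ modulo numerical equivalence.

$T_p$ is equivalent to $D_p$ together with the algebraicity of Tate classes [Ta, Thm. 2.9]. $D_0$ is equivalent to the Lefschetz standard conjecture, and follows from the Hodge conjecture [Kl].

A motive is *even* if some exterior power vanishes, and *odd* if some symmetric power vanishes. It is *Kimura-finite* if it is the sum of an even and an odd motive, and *Schur-finite* if some Schur functor kills it.

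**Theorem A.** *Let $p>0$ and assume $T_p$.*

1. *(Beilinson's conjecture.) Rational and numerical equivalence agree on smooth projective varieties over finite fields of characteristic $p$.*
2. *(Parshin's conjecture.) For such varieties, $K_i(X)\otimes\mathbb Q=0$ for all $i>0$.*
3. *(The Kimura–O'Sullivan conjecture.) Every Chow motive over every field of characteristic $p$ is Kimura-finite.*
4. *(The generalized Bloch conjecture, as stated in [V2].) Let $X$ be smooth projective over an algebraically closed field of characteristic $p$. If its transcendental cohomology is supported in codimension $\ge c$, then the cycle class map is injective on $CH_i(X)$ for $i<c$.*

**Theorem B.** *For $p>0$, $D_p$ implies that every Chow motive over $\overline{\mathbb F}_p$ is Kimura-finite.*

**Theorem C.** *For any $p\geq 0$, $D_p$ implies that every geometric Voevodsky motive over an algebraically closed field of characteristic $p$ is Schur-finite.*

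*Moreover, $D_0$ implies that all smooth complex hypersurfaces and all complex projective K3 surfaces are Kimura-finite. It also implies that $z\times z'=z'\times z$ for zero-cycles $z,z'$ of degree zero on any such K3 surface, which is the question posed at the end of [V2].*

These theorems are implications: we do not prove $D_p$ or $T_p$. In characteristic zero we do not obtain Kimura-finiteness for all varieties, because the last step of Theorem B uses Frobenius.

### Previous results

* Voisin [V1] deduced the generalized Bloch conjecture from the Lefschetz standard conjecture for general complete intersections in varieties with trivial Chow groups. An unconditional variant is proved in [V2].
* Geisser [Ge] deduced Parshin's conjecture from Tate's and Beilinson's conjectures together. Kahn [Ka] deduced Beilinson's and Parshin's conjectures from Tate's conjecture together with Kimura-finiteness.
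* Balkan and Schreieder [BS] deduced Beilinson's conjecture from a generalized Tate conjecture for the fields $\mathbb F_q(x_1,\dots,x_n)$.
* Kimura-finiteness is known for motives of abelian type [Ki]; see [HK] for recent K3 examples. Ayoub [Ay] deduced Schur-finiteness from the conjectural conservativity of motivic nearby cycles.
* Proofs of Bloch's conjecture for surfaces with $p_g=0$ have been announced by Guletskii and in [OA]. We do not use them.

To my knowledge, neither Kimura- nor Schur-finiteness of all Chow motives was known to follow from the Hodge, Tate or standard conjectures.

### Method

As in Voisin's argument, we lift a cohomological identity to Chow groups in a family where the lifting can be controlled. Our family is the symmetric power $V^{(d)}$ of a motive $V$ on a curve, whose stalks are Kimura-finite by induction.

Automorphy of $V$ says that, after finitely many Radon transforms, the realization of $V^{(d)}$ has small support. The transforms of a Kummer motive vanish on that support. Conjecture $D_p$ turns this disjointness into an algebraic endomorphism. Transforming back gives an automorphism of $V^{(d)}$ that kills its twisted cohomology motive, which is therefore zero.

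## 2. Preliminaries

From now on assume $D_p$. The letter $k$ denotes any algebraically closed field of characteristic $p$. Schemes are separated and of finite type over a field.

Fix a prime $N\geq3$ with $N\ne p$. Let $DM(S)$ be the category of constructible motives with coefficients in $\mathbb Q(\mu_N)\subset\overline{\mathbb Q}_\ell$. Our vanishing statements descend to $\mathbb Q$. Write $\langle n\rangle=(n)[2n]$, and write $h_c$, $h$ for the two direct images to the point. We use the following standard facts.

**(M1)** $DM$ has the six operations, satisfies continuity, and has an $\ell$-adic realization $\rho$ commuting with the six operations. A motive whose geometric stalks all vanish is zero [CD].

**(M2)** $DM(S)$ has a weight structure [Bo, He]. The functors $f^*,f_!$ preserve weights $\le0$, and $f_*,f^!$ preserve weights $\geq 0$. Objects of weight zero are called *Chow motives*; over a field they are the usual ones. They are stable under proper direct image, smooth pullback and external product. Over $k$, their realizations are sums of shifted simple perverse sheaves [BBD].

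Over a field, if $M$ has weights $\ge a$ (respectively $\le a$), then $H^i(M)$ has weights $\ge i+a$ (respectively $\le i+a$).

**(M3)** For an open immersion $j$, the functor $j^*$ on Chow motives is full and essentially surjective [Wi].

Indeed, let $i$ be the closed complement. Fullness follows from $\mathrm{Hom}(i^*G,i^!G'[1])=0$. An extension of $G$ is the fibre of $j_*G\to i_*(i^*j_*G)_{w\geq1}$. By continuity, restriction to a generic point is also full.

**(M4)** An endomorphism of a Kimura-finite motive with zero realization is nilpotent [Ki, AK]. So homological idempotents and isomorphisms between such motives lift.

**(M5)** Fix a faithful character $\chi$ of $\mu_N$. Let $f$ be a function, or a section of the $N$-th power of a line bundle. Let $\mathcal K(f)$ be the $\chi$-part of the motive of the cover $y^N=f$ over $\{f\neq0\}$, extended by zero. Then $h_c(\mathbb G_m,\mathcal K(x))=0$.

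Suppose $j$ is the inclusion of the complement of a simple normal crossing divisor in a smooth variety. Suppose the unit $f$ has order prime to $N$ along each component. Then $j_!\mathcal K(f)=j_*\mathcal K(f)$, by étale-local reduction to dimension one. In particular this is a Chow motive. We then call $\mathcal K(f)$ *clean*.

**Lemma 2.1.** *Over every field of characteristic $p$, homological and numerical equivalence agree. Hence homological motives form a semisimple category [Ja].*

*Proof.* By taking norms, we may assume the field is algebraically closed. Let $z$ be a cycle on $X$ with nonzero class. Spread out to a smooth projective family $\mathcal X\to S$, with $S$ smooth and connected over the algebraic closure of the prime field. Choose a closed point $s\in S$.

Let $I\subset H^*(X_s)$ be the monodromy invariants. By Deligne's theorems [De], $H^*(\mathcal X)$ surjects onto $I$, and the monodromy is semisimple. So the intersection form is nondegenerate on $I$.

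Choose a Chow motive $A\to h(\mathcal X)$ whose cone has weights $\geq1$. By weights, $H^*(A)\to I$ is onto. By $D_p$, $I$ is a homological summand of both $A$ and $h(X_s)$. Thus $z_s\in I$ pairs nontrivially with an algebraic class in $I$, and that class lifts to $A$, hence to $\mathcal X$. Restricting to the generic fibre shows that $z$ is numerically nontrivial. ∎

## 3. Negligible morphisms

For $G,T\in DM(S)$ put $(G,T)=h_c(S,G\otimes T)$. For a simple perverse sheaf $P$ and a Chow motive $G$ on $S$, put
$$m_P(G)=\bigoplus_i\mathrm{Hom}(P,{}^pH^i\rho G).$$

**Definition.** A morphism $\theta:T'\to T$ in $DM(S)$ is *$P$-negligible* if every Chow motive $G$ on $S$ has an endomorphism $u$ such that $m_P(u)=\mathrm{id}$ and the map $(u,\theta):(G,T')\to(G,T)$ is zero. An object is $P$-negligible if its identity is.

A morphism that factors through a negligible morphism is negligible.

For dual projective bundles $Q,Q^\vee$ of relative dimension $n\ge 2$ over a base, let $R,R^\vee$ be the Radon transforms: pull back to the incidence variety and push forward. Call a perverse sheaf *constant* if it comes from the base. Up to shift and twist, $R$ and $R^\vee$ are mutually inverse $t$-exact equivalences modulo constant sheaves [Br, La]. So a nonconstant simple $P$ on $Q$ determines a nonconstant simple $P^\vee$ on $Q^\vee$.

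**Lemma 3.1.**

(a) *If $T'$ vanishes on the support of $P$, then every $\theta:T'\to T$ is $P$-negligible.*

(b) *Let $j$ be an open immersion with $j^*P\neq0$. Then $j_!\theta$ is $P$-negligible if and only if $\theta$ is $j^*P$-negligible.*

(c) *Let $\iota$ be a closed immersion. If $\iota_*\theta$ is $\iota_*P$-negligible, then $\theta$ is $P$-negligible.*

(d) *Let $P$ be nonconstant on $Q$. If $R\theta$ is $P^\vee$-negligible, then $\theta$ is $P$-negligible.*

(e) *Let $q:S'\to S$ be smooth with connected fibres of dimension $a$. Suppose $q$ has a section $\sigma$ landing in an open subset $j:U\to S'$. If $j_!j^*q^*T\to q^*T$ is $q^*P[a]$-negligible, then $T$ is $P$-negligible.*

*Proof.* (a) This is a variant of the motivic decomposition argument of [CH]. Let $i:Z\to S$ be the support of $P$, with generic point $\eta$. Weight decompositions give Chow motives $A,A'$ on $Z$ and maps
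$$A\to i^!G\to i^*G\to A',$$
where the first has cone of weights $\geq1$ and the last has fibre of weights $\le-1$. Call the composite $v$.

By Lemma 2.1 there is $w:A'_\eta\to A_\eta$ with $vwv=v$ in cohomology. Extend $w$ over $Z$ by (M3), and define
$$u:\ G\to i_*A'\xrightarrow{\,w\,}i_*A\to G.$$
It factors through a motive supported on $Z$, so it kills $(G,T')$.

Let $J$ be the image of $H^*(i^!G)_{\bar\eta}\to H^*(i^*G)_{\bar\eta}$. By the support conditions for intersection complexes, $J$ is the stalk of the sum of those simple summands of $\rho G$ whose support is exactly $Z$.

By weights, the map $\alpha:H^*(A_{\bar\eta})\to J$ is surjective and the map $\beta:J\to H^*(A'_{\bar\eta})$ is injective. Since $v=\beta\alpha$, the relation $vwv=v$ gives $\alpha w\beta=\mathrm{id}$. So $u$ is the identity on $J$, and hence on $m_P(G)$.

(b) This follows from (M3) and the equality $(G,j_!T)=(j^*G,T)$.

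(c) This follows from the full faithfulness of $\iota_*$.

(d) The hyperplanes through two points form a $\mathbb P^{n-2}$, or a $\mathbb P^{n-1}$ if the points coincide. The projective bundle formula therefore gives a triangle
$$C\to R^\vee RG\to G\langle1-n\rangle,$$
where $C$ is a Chow motive pulled back from the base. The triangle splits because all its terms have weight zero. So $G$ is a summand of $R^\vee G'$ for a Chow motive $G'$.

There are natural isomorphisms $(R^\vee G',T)=(G',RT)$ and $m_P(R^\vee G')\cong m_{P^\vee}(G')$. Choose $u'$ for $G'$, and let $u$ be the component of $R^\vee u'$ on $G$.

(e) Choose $u$ for $q^*G$. The map $\sigma_*T=\sigma_*\sigma^!q^!T\to q^!T$ factors through a twist of the given negligible morphism. On pairings with $q^*G$ it induces $(G,T)\to(G,q_!q^!T)$, which the counit splits. Hence $u$ kills $(q^*G,\sigma_*T)$; that is, $\sigma^*u$ kills $(G,T)$.

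Finally $m_P(\sigma^*u)=\mathrm{id}$, because $q^*[a]$ is $t$-exact and fully faithful on perverse sheaves. ∎

## 4. The automorphic step

Let $B/k$ be a smooth connected projective curve of genus $g\geq2$, with canonical bundle $\omega$. Let $E$ be an irreducible local system of rank $r$ on $B$. Its symmetric power $E^{(d)}[d]$ is a simple perverse sheaf on $B^{(d)}$.

Let $c\subset B(k)$ be a finite set, also viewed as a divisor. Call $T\in DM(B^{(d)})$ a *test along $c$* if, for every geometric point $L$ of $\mathrm{Pic}^d$, its pullback to $H^0(L)\setminus0$ is isomorphic to $\mathcal K(\prod_{x\in c}s(x))$.

**Theorem 4.1.** *Suppose $|c|\geq(r+2)^2g$ and $d$ is large in terms of $g,r,|c|$. Then every test $T$ along $c$ is $E^{(d)}[d]$-negligible.*

*More generally, $T\boxtimes T_0$ is $(E^{(d)}[d]\boxtimes P_0)$-negligible, for any motive $T_0$ and any simple perverse sheaf $P_0$ on another scheme.*

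The extra factor is carried unchanged through the proof, so we omit it.

### 4.1. The input from geometric Langlands

In this section the bundles $F$ of rank $i$ have degree $d+i(i-1)(g-1)$. Call $F$ *good* if $\mathrm{Hom}(F,\omega^{r+2})=0$. For $i\le r$, let $\mathcal B_i$ be the stack of good bundles of rank $i$. It carries dual vector bundles
$$W_i=\mathrm{Hom}(\omega^{i-1},F),\qquad W_i^\vee=\mathrm{Ext}^1(F,\omega^i).$$
Extensions with good middle term form an open substack of $W_i^\vee$. It is also the open substack of nowhere vanishing maps in $W_{i+1}$.

**Theorem** (Frenkel–Gaitsgory–Vilonen [FGV, §§3, 5, 6]; Gaitsgory [Ga]). *For $d\gg0$ there are $\mathbb G_m$-equivariant perverse sheaves $\mathcal F_i$ on $W_i\setminus0$ for $1\le i\le r$, each simple or zero, such that, up to shifts:*

1. *$\mathcal F_1$ is the pullback of $E^{(d)}$;*
2. *on the common open substack above, $\mathcal F_{i+1}$ is the Fourier transform of the intermediate extension of $\mathcal F_i$ to $W_i$;*
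3. *$\mathcal F_r$ is the pullback of a perverse sheaf on $\mathcal B_r$.*

These are the cleanness and descent theorems for Laumon's construction, restricted to locally free sheaves. In characteristic zero one uses their $D$-module form, the Riemann–Hilbert correspondence, and the homogeneous Fourier transform [La].

### 4.2. The transforms of the test

For a family of bundles $F$ of rank $i$, with a fibrewise nonzero map $s:\omega^{i-1}\to F$ given up to scalar, we define a motive $T(F,s)$ on the base.

For $i=1$ it is the pullback of $T$. Now let $(F^+,t)$ have rank $i+1$. Where $t$ is nowhere vanishing, put $F=F^+/t$ and let $e\in\mathrm{Ext}^1(F,\omega^i)$ be the extension class. Set
$$T(F^+,t)=h_c\big(\{[s]\in\mathbb P\,\mathrm{Hom}(\omega^{i-1},F):\langle e,s\rangle=0\},\ T(F,s)\big),\tag{1}$$
with the direct image taken over the base, and extend by zero. The construction commutes with base change.

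For $i\geq2$, call $F$ *special* if it has a line subbundle $A$ such that $F/A$ has a filtration with graded pieces $\omega^{i-1}(c),\dots,\omega(c)$. Then $\deg A=d-(i-1)|c|$. Special bundles are good, by the bound on $|c|$.

The bundles $F/A$ lie in a bounded family independent of $d$. Since $d$ is large, $A$ is unique, and $\mathrm{Ext}^1(-,A)$ vanishes on all the bounded families occurring below.

For $\bar s:\omega^{i-1}\to F/A$ with zero divisor exactly $c$, let $Z(\bar s)$ be the variety of its nowhere vanishing lifts $s$. The values $s_x$ at the points $x\in c$ lie in the fibres of $A\omega^{1-i}$. After trivializing these fibres and choosing a linear splitting,
$$Z(\bar s)\cong\mathbb G_m^{c}\times\mathbb A^a.$$
For $i=1$, call every $F$ special. Put $A=F$ and $\bar s=0$, and let $Z(0)$ consist of the sections vanishing at no point of $c$.

Call a motive on $Z=\mathbb G_m^c\times\mathbb A^a$ *Kummer* if it lies in the thick subcategory generated by the objects $\mathcal K(\prod s_x)\otimes C$, with $C\in DM(k)$. We need two properties.

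**(K1)** *Let $M$ be Kummer and $e$ an affine-linear function on $Z$. Then $h_c(\{e=0\},M)=0$, unless $e=e_0+\sum e_xs_x$ with $e_x\neq0$ for all $x\in c$.*

If $e$ involves $\mathbb A^a$, its zero set is an affine bundle over $\mathbb G_m^c$. Otherwise, if some $e_x=0$, its zero set has a factor $\mathbb G_m$. In both cases apply (M5).

**(K2)** *If $M\in DM(Z\times Y)$ is Kummer over every geometric point of $Y$, then $\mathrm{pr}_{Z!}M$ is Kummer.*

By continuity, over a finite cover of some nonempty open subset of $Y$, $M$ lies in the thick subcategory generated by external products with $\mathcal K(\prod s_x)$. Use the trace of the cover and noetherian induction.

The next lemma is a geometric form of the computation underlying Voronoi summation.

**Lemma 4.2.** *The following hold in ranks $1\le i\le r+1$, over every algebraically closed extension of $k$.*

(a) *If $T(F,s)\ne0$, then $F$ is special and $s$ lies in some $Z(\bar s)$.*

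(b) *The restriction of $T(F,\cdot)$ to each $Z(\bar s)$ is Kummer.*

*Proof.* For $i=1$ this is the definition of a test. Assume the lemma in rank $i$.

We compute (1) by integrating first over $Z(\bar s)\cap e^\perp$ and then over $[\bar s]$. For $i=1$, this replaces the domain by a trivial $\mathbb G_m$-bundle over it. That is harmless, because (1) is then a shifted direct summand of the result.

(a) Suppose $T(F^+,t)\neq0$. Then $F$ is special. By (K1), the restriction of $e$ to $\mathrm{Hom}(\omega^{i-1},A)$ is $\sum e_xs_x$ with all $e_x\neq0$.

By Serre duality, $A^+=A(-c)$ lifts to $F^+$, while no $A(-c+x)$ with $x\in c$ does. So $A^+$ is a subbundle. The preimage of $A$ in $F^+$, divided by $A^+$, is a line bundle into which $t$ maps $\omega^i$ with cokernel $A/A(-c)$. It is therefore $\omega^i(c)$.

Thus $F^+/A^+$ is an extension of $F/A$ by $\omega^i(c)$, and the image $\bar t$ of $t$ in it has zero divisor $c$.

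(b) Fix a special $F^+\supset A^+$ and a map $\bar t$ with zero divisor $c$. The saturation of $\bar t$ is $\omega^i(c)$. Its preimage in $F^+$ splits as $A^+\oplus\omega^i(c)$. Let $F'$ be the quotient of $F^+$ by this preimage.

A point $t\in Z(\bar t)$ has the form $(\tau,1)$, where $\tau:\omega^i\to A^+$ has nonzero values $t_x$ on $c$. Then $F^+/t$ is an extension of $F'$ by $A=A^+(c)$. Since $\mathrm{Ext}^1(F',A)=0$ and $Z(\bar t)$ is affine, this family of quotients is constant, equal to $F=A\oplus F'$. If $F$ is not special, the motive is zero. So assume it is special.

We compute the extension class $e(t)$.

* A map $s:\omega^{i-1}\to A$ lifts to $(s,0)$ away from $c$ and to $(0,-s/\tau)$ near $c$. Hence $\langle e(t),s\rangle=\pm\sum_{x\in c}\mathrm{Res}_x(s/\tau)$.
* Let $\bar s:\omega^{i-1}\to F'$ have zero divisor $c$. The pushout of $e(t)|_{F'}$ along $\omega^i\to\omega^i(c)$ is the fixed extension $F^+/A^+$. The number $\langle e(t),\bar s\rangle\in H^1(\omega)$ is the restriction of this fixed extension to $\omega^{i-1}(c)\subset F'$. So it is a constant $e_0(\bar s)$, independent of $t$.

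With suitable trivializations, the incidence condition on $Z(\bar t)\times Z(\bar s)$ is therefore
$$e_0(\bar s)+\sum_{x\in c}s_x/t_x=0 .$$
The substitution $s_x=t_xs_x'$ makes the incidence variety a product with $Z(\bar t)$. It turns $\mathcal K(\prod s_x)$ into $\mathcal K(\prod t_x)\boxtimes\mathcal K(\prod s'_x)$. So the inner integral is Kummer in $t$ for each $\bar s$. Now apply (K2). ∎

### 4.3. Proof of Theorem 4.1

To use motives on schemes only, we rigidify the bundles. Put $\mathcal H=(\omega^{-1})^{\oplus m}$. Let $S_i$ classify good bundles $F$ of rank $i$ with a generically surjective map $\phi:\mathcal H\to F$. It is open in a Quot scheme of $\mathcal H^\vee$, and also open in a vector bundle over $\mathcal B_i$.

Let $S_i'\subset S_i$ be the open set where $k^m\to H^0(F\omega)$ has rank at least $d+g-1$. Choose $m$ so large that $S_1'\to\mathrm{Pic}^d$ has a section. This is possible because the vector bundle on $\mathrm{Pic}^d$ with fibres $H^0(L\omega)$ has a globally generated twist.

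On $\Pi_i=\mathbb P(W_i)\to S_i$ we have:

* the pullback $P_i$ of $\mathcal F_i$, a perverse sheaf that is simple or zero;
* the motive $T_i=T(F,s)$;
* the map $\theta_i:T'_i\to T_i$, where $T_i'$ is the extension by zero of the restriction of $T_i$ over $S_i'$.

**Claim.** *If $P_i\neq0$, then $\theta_i$ is $P_i$-negligible.*

Since $\Pi_1=S_1\times_{\mathrm{Pic}^d}B^{(d)}$, the case $i=1$ and Lemma 3.1(e) give the theorem. We prove the claim by descending induction on $i$.

Let $\widetilde W_i^\vee=\mathrm{Ext}^1(\mathrm{cone}\,\phi,\omega^i)$. It classifies extensions $0\to\omega^i\xrightarrow{t}F^+\to F\to0$ together with a lift $\phi^+$ of $\phi$. There is an exact sequence of vector bundles on $S_i$,
$$0\to\mathrm{Hom}(\mathcal H,\omega^i)\to\widetilde W_i^\vee\to W_i^\vee\to0 .$$
Put $Q_i=\mathbb P(\widetilde W_i)$. Then $\iota:\Pi_i\to Q_i$ is a projective subbundle of positive codimension, so $\iota_*P_i$ is nonconstant. By Lemma 3.1(c) and (d), it suffices to prove that $R\iota_*\theta_i$ is negligible for $P^\vee=(\iota_*P_i)^\vee$.

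By (1), $R\iota_*T_i=T(F^+,t)$. By [La, 1.6 and 1.7], $P^\vee$ is obtained by pulling back to $\widetilde W^\vee_i$ the Fourier transform of the intermediate extension of $\mathcal F_i$.

*The case $i=r$.* By descent, $P^\vee$ is supported on split extensions. Their middle terms are not good, hence not special. Apply Lemmas 4.2(a) and 3.1(a).

*The case $i<r$.* Let $O\subset Q_i^\vee$ be the open set where $F^+$ is good and $\phi^+$ is generically surjective. It is also the open subset of $\Pi_{i+1}$ where $t$ is nowhere vanishing. On $O$ we have $P^\vee=P_{i+1}$ and $R\iota_*T_i=T_{i+1}$. Moreover $T_{i+1}$ vanishes outside $O$.

We check that $R\iota_*T_i'$ vanishes outside the part of $O$ lying over $S'_{i+1}$. At a point where it is nonzero, $F^+$ is special, and $k^m\to H^0(F^+\omega)$ has rank at least $d+g-1$. Each graded piece of $F^+\omega$ has $h^1=0$ and $h^0\geq|c|$. So any subsheaf of $F^+\omega$ of smaller rank has
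$$h^0\le\chi(F^+\omega)-|c|=d+(i+1)^2(g-1)-|c|<d+g-1 .$$
Hence $\phi^+$ is generically surjective, as required.

It follows that $R\iota_*\theta_i$ factors through the extension by zero of $\theta_{i+1}|_O$. If $P^\vee|_O=0$, apply Lemma 3.1(a). Otherwise apply the induction hypothesis and Lemma 3.1(b), first for $O\subset\Pi_{i+1}$ and then for $O\subset Q_i^\vee$. ∎

## 5. Integration over a line

**Theorem 5.1.** *Let $V$ be a Chow motive on $\mathbb P^1_k$ and $n$ an integer. Suppose that:*

1. *$\rho V[n]$ is a sheaf $\mathcal V$, with no nonzero punctual sections and with finite local monodromy groups;*
2. *every geometric stalk of $V[n]$ is even.*

*Let $\gamma$ be a squarefree polynomial of sufficiently large degree divisible by $N$, with roots outside a certain finite set. Then $h_c(\mathbb P^1,V\otimes\mathcal K(\gamma))[n+1]$ is even. The degree bound and the finite set are unchanged by extension of $k$.*

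*Proof.* Choose a finite separable cover $\beta:B\to\mathbb P^1$ of genus $\geq2$ that kills the local monodromy. Generically, $\beta^*\mathcal V$ agrees with a local system on $B$. By (M2) this is a sum $\bigoplus E_\alpha$ of irreducible ones.

Take $\gamma$ with roots outside the branch locus, and such that $c=\beta^{-1}\{\gamma=0\}$ satisfies the bound of Theorem 4.1 for every $E_\alpha$.

Let $\pi:(\mathbb P^1)^d\to\mathbb P^d$ be the quotient map to the space of binary forms $\xi$. Put
$$G=\big(\pi_*V[n]^{\boxtimes d}\big)^{\mathfrak S_d}[-nd],\qquad T=\mathcal K\Big(\prod_{\gamma(a)=0}\xi(a)\Big).$$
Then $G$ is a Chow motive, and the Künneth formula gives
$$(G,T)[nd]=\mathrm{Sym}^d\,h_c(\mathbb P^1,V[n]\otimes\mathcal K(\gamma)).$$
A shift by one exchanges symmetric and exterior powers. So we must show that $(G,T)=0$ for large $d$.

Let $\mathcal R$ be the image of $\mathrm{End}(G)$ in the endomorphisms of the geometric generic stalk of $\rho G$. It is semisimple, by (M3) and Lemma 2.1. Let $\mathcal I\subset\mathcal R$ be the image of the two-sided ideal of endomorphisms killing $(G,T)$.

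**We claim that $\mathcal I=\mathcal R$.** Otherwise there is a nonzero central idempotent $e$ with $e\mathcal I=0$.

Generically, $(\bigoplus E_\alpha)^{(d)}$ is the sum of the direct images of the sheaves $\boxtimes_\alpha E_\alpha^{(d_\alpha)}$ with $\sum d_\alpha=d$. So there is a choice of $(d_\alpha)$ with the following property. For the finite, generically étale map
$$f:\prod B^{(d_\alpha)}\to\mathbb P^d,$$
the image of $f^*e$ generically contains the simple sheaf $P=\boxtimes E_\alpha^{(d_\alpha)}[d]$.

The motive $f^*T$ is an external product of tests along $c$, since $(\mathrm{Nm}\,s)(a)=\prod_{\beta(x)=a}s(x)$. As $d$ is large, some $d_\alpha$ is large. By Theorem 4.1, $f^*T$ is $P$-negligible.

Extend $f^*G$ from a dense open subset to a Chow motive $G'$. Define $\mathcal I'\subset\mathcal R'$ from $(G',f^*T)$ as above. Negligibility gives an element of $\mathcal I'$ whose product with $f^*e$ is nonzero. The trace form of the semisimple algebra $\mathcal R'$ is nondegenerate. Hence some $u'\in\mathrm{End}(G')$ killing $(G',f^*T)$ has $\mathrm{Tr}(f^*e\cdot u')\neq0$.

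By (M3), extend the generic unit and trace maps to $a:G\to f_*G'$ and $b:f_*G'\to G$. Then $v=b\circ f_*u'\circ a$ kills $(G,T)$, and
$$\mathrm{Tr}(ev)=\deg f\cdot\mathrm{Tr}(f^*e\cdot u')\neq0 .$$
This contradicts $e\mathcal I=0$ and proves the claim.

So some $u\in\mathrm{End}(G)$ kills $(G,T)$ and has realization generically equal to the identity. By hypothesis 1, the sheaf $\rho G[nd]$ has no nonzero sections with nowhere dense support. Hence $\rho(u)=\mathrm{id}$.

By hypothesis 2, the geometric stalks of $G[nd]$ are even. By (M4), $u$ is invertible on each of them, so $u$ is an automorphism by (M1). Since it kills $(G,T)$, we get $(G,T)=0$. ∎

## 6. Affine varieties

Let $U/k$ be smooth of dimension $n$, and $f$ a unit on $U$. Say that $(U,f)$ *has property* (A) if some exterior power of the canonical map
$$\nu:h_c(U,\mathcal K(f))[n]\to h(U,\mathcal K(f))[n]$$
vanishes. When $f=1$ we say that $U$ has (A).

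Let $\tilde U$ be the cover $y^N=f$. Then $\mathrm{Hom}(h_c(\tilde U^d),h(\tilde U^d))=CH_{nd}(\tilde U^{2d})$. So $\wedge^d\nu=0$ is equivalent to the following relation among graphs of automorphisms of $\tilde U^d$:
$$\sum_{\sigma\in\mathfrak S_d,\ \zeta\in\mu_N^d}\mathrm{sgn}(\sigma)^{n+1}\chi(\zeta_1\cdots\zeta_d)\,[\Gamma_{\sigma\zeta}]=0.\tag{2}$$

**Property (A) specializes** in a flat family over a smooth curve, provided the reduced special fibre is smooth and connected. Indeed, if that fibre has multiplicity $\mu$, each graph in (2) specializes to $\mu^d$ times the corresponding graph.

**Theorem 6.1.** *For every nonzero polynomial $f$ on $\mathbb A^m_k$, the pair $(\{f\neq0\},f)$ has* (A).

*Proof.* We use induction on $m$, for all $k$ at once. By specialization, we may take $f$ general of a degree $\delta\geq3$ prime to $N$.

For $m=1$, the motive is a summand of $h^1$ of a curve, which is odd [Ki].

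Let $m=n+1\geq2$, with coordinates $(x,t)$, and put $U=\{f\ne0\}$. Blow up in $\mathbb P^{n+1}$ the base locus of the pencil $t=\mathrm{const}$. On this compactification $\mathcal K(f)$ is clean, since $f$ has orders $1,-\delta,-\delta$ along the boundary components. Its direct image $V$ on $\mathbb P^1$ is therefore a Chow motive, and $V_\infty=0$. We check the hypotheses of Theorem 5.1.

For $t\in\mathbb A^1$, the hypersurface $f_t=0$ is transverse to the hyperplane at infinity. It has at most one singular point, an ordinary quadratic one, because worse behaviour occurs in codimension $\geq2$ in the space of polynomials. After blowing up that point, $f_t$ has boundary orders $1,2,-\delta$. So $\mathcal K(f_t)$ is clean, and
$$V_t=h_c(U_t,\mathcal K(f_t))=h(U_t,\mathcal K(f_t)).$$
By induction $V_t[n]$ is even. By Artin vanishing, $\mathcal V=\rho V[n]$ is a sheaf.

This sheaf is lisse where $f_t=0$ is smooth. Near infinity it is a lisse sheaf tensored with $\mathcal K(t^\delta)$.

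Let $t$ be a singular value, and $\bar\eta$ a geometric generic point of the line near $t$. Since $U\to\mathbb A^1$ is smooth, there are inertia-equivariant maps, with coefficients in $\mathcal K(f)$,
$$H^n_c(U_t)\to H^n_c(U_{\bar\eta})\to H^n(U_{\bar\eta})\to H^n(U_t).$$
Their composite is the canonical isomorphism. So $\mathcal V_t$ is an equivariant direct summand of $\mathcal V_{\bar\eta}$.

Its complement has rank one, because $\mathcal K(f)$ is tame and an ordinary quadratic singularity changes the Euler characteristic by one. By quasi-unipotence, inertia acts on the complement through a finite group. Thus both hypotheses hold.

Apply Theorem 5.1 over $\overline{k(\epsilon)}$ with $\gamma=1-\epsilon t^a$, where $a$ is a large power of $N$. It shows that $(\{f\gamma\neq0\},f\gamma)$ has (A). Now specialize to $\epsilon=0$. ∎

**Corollary 6.2.** *Let $U/k$ be smooth, connected and affine of dimension $n$. Then $U$ has* (A) *in each of the following cases:*

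1. *$[\Omega_U]=n$ in $K_0(U)$;*
2. *$p>0$ and $[\Omega_U]$ is an integral combination of classes of line bundles.*

*Proof.* **Step 1.** Suppose $U=Z_{\rm red}$, where $Z$ is cut out by $b$ polynomials $h_1,\dots,h_b$ in an open set $O\subset\mathbb A^{n+b}$. Consider the family over the $\epsilon$-line
$$\{(x,y)\in O\times(\mathbb A^1\setminus\{0,1\})^b:\ h_i(x)=\epsilon y_i\},\qquad f=\prod y_i(1-y_i).$$
It is flat, being a complete intersection with fibres of constant dimension. Its generic fibre has (A) by Theorem 6.1, since (2) restricts to open subsets. Hence so does its reduced special fibre $U\times(\mathbb A^1\setminus\{0,1\})^b$.

For this special fibre, $\nu=\nu_U\otimes\mathrm{id}_{J^{\otimes b}}$, where $J=h_c(\mathbb A^1,\mathcal K(y(1-y)))[1]$. By cleanness, $J$ is a shifted rank-one summand of $h^1$ of a curve. It is therefore even and invertible, and can be cancelled. So $U$ has (A).

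**Step 2.** It now suffices to find a local complete intersection $Z\subset\mathbb A^m$ with $Z_{\rm red}=U$ whose conormal bundle has class $m-n$ in $K_0(U)$. Indeed, after increasing $m$ that bundle becomes free, and lifts of a basis cut out $Z$ in a neighbourhood. In case 1, take $Z=U$.

In case 2, let $I$ be the ideal of rank-zero elements in the subring of $K_0(U)$ generated by line bundles. Then $I^{n+1}=0$, and the Frobenius pullback $\psi$ acts on $I^j/I^{j+1}$ by $p^j$. So $I/(\psi-1)I$ is killed by $\kappa=\prod_{j=1}^n(p^j-1)$.

Put $a=n!\,\kappa$. Then $[L^a]-1\in\kappa I$ for every line bundle $L$. The classes $[L]-1$ generate the torsion group $I/(\psi-1)I$ as a monoid. Hence there are line bundles $L_j$ and a vector bundle $\mathcal E$ with
$$n-[\Omega_U]=\sum_j([L_j]-[L_j^a])+[\mathcal E]-\psi[\mathcal E].$$
In $\mathrm{Spec}\,\mathrm{Sym}(\mathcal E\oplus\bigoplus L_j)$, define $Z$ by the $p$-th powers of the sections of $\mathcal E$ and the $a$-th powers of the sections of the $L_j$. Embed this total space in $\mathbb A^m$. The displayed identity says that the conormal bundle of $Z$ has class $m-n$. ∎

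## 7. Proofs of the main theorems

Let $X$ be smooth, connected and projective of dimension $n$, and let $U\subset X$ be an affine open set with (A). Let $Y\to X\setminus U$ be an alteration, with $Y$ smooth and projective. Write
$$r:h(X)\to h(Y),\qquad g:h(Y)\langle-1\rangle\to h(X)$$
for the restriction and Gysin maps. Let $\mathsf a_d$ be the antisymmetrizer if $n$ is even, and the symmetrizer if $n$ is odd.

By (2) and the localization sequence, for some $d$ the cycle $\mathsf a_d$ is supported on $X^{2d}\setminus U^{2d}$. This means that
$$\mathsf a_d=\sum_{i=1}^d(\alpha_i\circ r_i+g_i\circ\beta_i)\quad\text{on }h(X)^{\otimes d},\tag{3}$$
where $r_i$ and $g_i$ denote $r$ and $g$ acting on the $i$-th factor, and $\alpha_i,\beta_i$ are correspondences.

### Proof of Theorem C

**Schur-finiteness.** Schur-finite motives form a thick subcategory [Ma], so it suffices to treat $h(X)$. Choose $U$ with $\Omega_U$ free, so that (3) holds. By induction on dimension, there is $t$ such that $h(Y)$ is killed by every partition containing the $t\times t$ square.

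Take a multiple $s$ of $d$ with $s>4dt$. Let $e\in\mathbb Q[\mathfrak S_{s^2}]$ be the central idempotent of the $s\times s$ square, and put $\mathsf a=\mathsf a_d^{\otimes s^2/d}$. Then $e\mathsf a\ne0$ in the group algebra, because the rows and columns of the square divide into blocks of length $d$.

Expand $\mathsf a$ using (3). Each term begins with $r$ on at least $s^2/2d$ factors, or ends with $g$ on at least that many. Every partition inside the $s\times s$ square with at least $s^2/2d>2st$ boxes contains the $t\times t$ square. By the branching rule, $e\mathsf ae$ therefore acts by zero on $h(X)^{\otimes s^2}$.

The block of $e$ is a simple algebra, so $e$ itself acts by zero. Thus $h(X)$ is Schur-finite.

**Hypersurfaces.** Let $X=\{f=0\}\subset\mathbb P^{n+1}_{\mathbb C}$ be smooth of degree $\delta$, and choose $N\nmid\delta$. By cleanness and Theorem 6.1, $M=h_c(\mathbb A^{n+2},\mathcal K(1+f))$ is a Kimura-finite Chow motive.

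Blow up the origin and divide by $\mu_\delta$. We obtain the total space $L$ of $\mathcal O(-\delta)$, on which $f$ is fibrewise linear. By (M5), only the fibres over $X$ contribute, so
$$h_c(L,\mathcal K(1+f))=h(X)\langle-1\rangle .$$
By the blow-up formula, this is the sum of $M^{\mu_\delta}$ and Tate motives. So $h(X)$ is Kimura-finite.

**K3 surfaces.** Choose an ample divisor whose components are rational curves [MM]. Let $U$ be its complement and $Y$ its normalization. All points of this divisor have the same class $o$, and $c_2(X)=24o$ [BV]. So $[\Omega_U]=2$, and (3) holds.

Let $M$ be the transcendental summand of $h(X)$ defined using $o$. The map $r$ vanishes on $M$, and $g$ has zero component in $M$. By (3), $\wedge^dM=0$.

Let $A$ be the Kuga–Satake variety. The spin representation embeds $\wedge^2H^2(M)$ in $H^1(A)^{\otimes2}(-1)$. This embedding is motivated [An], hence algebraic under $D_0$. By (M4), $\wedge^2M$ is a summand of $h(C\times C)\langle-1\rangle$ for a curve $C$, so $CH^4(\wedge^2M)=0$. This group contains $z\times z'-z'\times z$. ∎

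### Proof of Theorem B

The use of Deligne's gcd theorem here is modelled on Gabber's argument [Gb]. We use induction on $n=\dim X$, and may assume $n\geq2$.

**Reductions.** Replace $X$ by a general $n$-dimensional complete intersection in the flag bundle of $\Omega_X$. The new motive contains the old one as a summand, and now $[\Omega_X]$ is a combination of line bundles. By Corollary 6.2, relation (3) holds for every smooth ample divisor $Y\subset X$.

Write $h(X)=M\oplus M'$, where $M'$ is Kimura-finite and $M$ has no nonzero Kimura-finite summand. This is possible because nonzero Kimura-finite motives have nonzero cohomology. Let $\iota_0,\pi_0$ be the inclusion and projection for $M$. We show that $M$ is Kimura-finite, and hence zero.

Any endomorphism of $M$ that factors through a Kimura-finite motive is nilpotent. Indeed, it is algebraic over $\mathbb Q$ by (M4). If it were not nilpotent, some polynomial in it without constant term would be a nonzero idempotent with Kimura-finite image.

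Choose $\mathbb F_q$ over which these data and a general Lefschetz pencil of high degree are defined. Let $F$ be the Frobenius. Deligne's gcd theorem [De, 4.5.1] gives the following.

> For every $\lambda\in\overline{\mathbb Q}_\ell^\times$ there are $e\geq1$ and a smooth member $Y/\mathbb F_{q^e}$ of the pencil such that $\lambda^e$ is not an eigenvalue of $F^e$ on the vanishing cohomology of $Y$.

**The relation given by one divisor.** Let $Y/\mathbb F_{q^e}$ be any smooth member. Its motive is Kimura-finite by induction. By hard Lefschetz, $D_p$ and (M4), we have $h(Y)=C\oplus V$ over $\mathbb F_{q^e}$, where $V$ realizes the vanishing cohomology and $C$ the image of $H^*(X)$. For the same reasons, the component $r_C$ has a right inverse $a$, and the component $g_C$ has a left inverse $b$. Put
$$\iota=(1-ar_C)\iota_0,\qquad\pi=\pi_0(1-g_Cb).$$
Then $r\iota$ factors through $V$, and $\pi g$ factors through $V\langle-1\rangle$. Also $\pi\iota-1$ factors through $C\oplus C\langle-1\rangle$, so $\pi\iota$ is invertible.

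By (M4), a power $Q_Y$ of the characteristic polynomial of $F^e$ on $V\oplus V\langle-1\rangle$ annihilates $F^e$ on that motive. Put $w=Q_Y(F^e)\in\mathrm{End}(M)$. Since $F^e$ commutes with all morphisms defined over $\mathbb F_{q^e}$, we have $r\iota w=0$ and $w\pi g=0$.

Compose (3) with $(w\pi)^{\otimes d}$ on the left and $(\iota w)^{\otimes d}$ on the right, and cancel $\pi\iota$. This gives
$$\mathsf a_d\circ\big(Q_Y(F^e)^2\big)^{\otimes d}=0\quad\text{on }M^{\otimes d}.\tag{4}$$

**Varying the divisor.** Consider the polynomials $Q\in\mathbb Q[t]$ such that $\mathsf a_d\circ Q(F)^{\otimes d}=0$ on $M^{\otimes d}$ for some $d$. By the binomial expansion they form an ideal. By (4), it contains every $Q_Y(t^e)^2$.

A common root $\lambda$ of this ideal would be nonzero. At most one of $\lambda$ and $\lambda/q$ has weight $n-1$. So the gcd theorem provides $Y$ with $Q_Y(\lambda^e)\neq0$, a contradiction.

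Hence the ideal contains $1$. That is, $\mathsf a_d=0$ on $M^{\otimes d}$ for some $d$. ∎

### Proof of Theorem A

**Parts 1 and 2.** Given Theorem B, this is the argument of [Ge, Ka]. Over $\mathbb F_q$, use (M4) to decompose $h(X)\langle j\rangle$ into motives $M$ that are numerically simple.

If $M\not\cong\mathbf 1$, then by $T_p$ the number $1$ is not an eigenvalue of $F$ on $M$. So $F-1$ is invertible on $M$. But $F$ acts as the identity on $\mathrm{Hom}(\mathbf 1,M[i])$, so these groups vanish for all $i$. If $M\cong\mathbf 1$, they equal $\mathbb Q$ for $i=0$ and vanish otherwise.

Both statements follow, since $K_i(X)_{\mathbb Q}=\bigoplus_j\mathrm{Hom}(\mathbf 1,h(X)\langle j\rangle[-i])$.

**Part 3.** By parts 1 and 2, Chow motives over $\overline{\mathbb F}_p$ form a semisimple category with no morphisms of nonzero degree. So every object of $DM(\overline{\mathbb F}_p)$ is a sum of shifted Chow motives, and $\rho$ is faithful. In particular the cycle class map is injective on every smooth variety over $\overline{\mathbb F}_p$.

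Let $u$ be a homologically trivial endomorphism of $h(X)$, over any field of characteristic $p$. After extending the field, spread it out to a smooth projective family $f:\mathcal X\to S$ with $S$ smooth over $\overline{\mathbb F}_p$. It acts by zero on each $R^if_*\mathbb Q_\ell$. So its class in
$$\mathrm{End}(Rf_*\mathbb Q_\ell)=H^{2n}(\mathcal X\times_S\mathcal X,\mathbb Q_\ell(n))$$
is nilpotent. By injectivity, $u$ is nilpotent.

By Lemma 2.1 and [Kl], the projector onto even cohomology is algebraic, and it now lifts to a Chow projector. A high exterior power of its image, and a high symmetric power of its kernel, have zero cohomology. Their identity maps are nilpotent, so they vanish.

**Part 4.** By part 3 and Lemma 2.1, $h(X)$ is the sum of Tate motives and a motive $M$ realizing the transcendental cohomology. Let $W$ be a smooth projective alteration of a supporting subset, which we may take of pure codimension $c$.

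By weights, $H^*(M)$ lies in the image of the Gysin map from $W$. By duality, $H^*(M)\to H^*(W)$ is injective. By semisimplicity and (M4), $M$ is a summand of $h(W)$. For $i<c$ we have $n-i>\dim W$, so
$$CH^{n-i}(M)\subset CH^{n-i}(W)=0 .$$
The cycle class map is injective on the Tate summands, and the result follows. ∎
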